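\documentclass[12pt]{article}
\title{A large Hilbertian NIP field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\RV}{\operatorname{RV}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Kk}{\mathbb{K}}
\newcommand{\Mm}{\mathbb{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\tl}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
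\newtheorem{claim}[theorem]{Claim}

\begin{document}
\maketitle

\begin{abstract}
  We construct a field of characteristic $0$ that is NIP, large, and
  Hilbertian. It is neither algebraically closed nor real closed, and no
  elementarily equivalent field has a non-trivial henselian valuation.
  Thus Shelah's conjecture on NIP fields fails even for large fields,
  although the stable fields conjecture holds for them. The field is the
  fraction field of a NIP henselian local domain. Like the recent
  counterexample to the stable fields conjecture, our result is
  conditional on the geometric Lang conjecture, a proof of which has been
  announced.
\end{abstract}

\section{Introduction}

Shelah's conjecture predicts that an infinite NIP field is separably
closed, is real closed, or carries a non-trivial henselian valuation; see
\cite{AJ} for the conjecture and \cite{Simon} for background on NIP. It
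holds in finite dp-rank \cite{dpfinite}, and it implies the older
conjecture that infinite stable fields are separably closed. The latter
has now been proved in positive characteristic \cite{CFTY}. In
characteristic $0$, Conant, Freitag, Terry, Tran, Walsberg, and Ye
\cite{new} have given a counterexample, using the geometric Lang
conjecture.

This leaves the case of \emph{large} fields, those over which a curve with
a smooth rational point always has infinitely many rational points.
Separably closed, real closed, and henselian fields are all large.
Johnson, Tran, Walsberg, and Ye \cite{JTWY} proved that large stable
fields are separably closed, so the field of \cite{new} is not large. One
might therefore hope that largeness is the hypothesis missing from
Shelah's conjecture, so that at least the weaker of these statements
holds:
\begin{itemize}
\item A large NIP field is separably closed, is real closed, or has a
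  non-trivial henselian valuation.
\item A large NIP field is elementarily equivalent to a field with a
  non-trivial henselian valuation.
\end{itemize}
We show that both fail. The counterexample is the union of a tower of
fields, in which the construction of \cite{new} alternates with passage to
Puiseux series. The first operation makes the union Hilbertian, and the
second makes it large. The difficulty is to prove NIP, because a single
formula can depend on arbitrarily distant levels of the tower.

Admissible extensions and admissible closure are taken from \cite{new}. We
claim no novelty for the auxiliary results about them in
Section~\ref{sec-adm}, which may overlap with the stability proof there.
Limits of infinite sequences of valued fields go back to Prestel and
Ziegler \cite{PZ}, and our rings are iterated pseudo-valuation domains in
the sense of \cite{HH}. Proving NIP for valued fields by counting types is
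a method of Delon \cite{Delon}.

\subsection{Main results}
All fields have characteristic $0$. Throughout, we assume the
\emph{geometric Lang conjecture}: a smooth projective complex variety of
general type has a non-empty Zariski open subset such that every
subvariety meeting it is of general type. A proof has been announced by
OpenAI; see \cite[Theorem~3.4]{new}. We have not checked that proof. The
conjecture enters only through Fact~\ref{lang}.

In Section~\ref{sec-tower} we construct a countable field $\Kk$ and prove:
\begin{itemize}
\item $\Kk$ is Hilbertian and large, and it is the fraction field of a
  henselian local domain $R_0 \ne \Kk$ (Proposition~\ref{algebra}).
\item Types in $(\Kk,R_0)$ are determined by the isomorphism types of
  certain ``closed'' subfields (Theorem~\ref{qe}).
\end{itemize}
In Section~\ref{sec-count} we count these isomorphism types, and obtain:
\begin{itemize}
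\item $(\Kk,R_0)$ is NIP (Theorem~\ref{nip}).
\item Shelah's conjecture fails for large fields, even up to elementary
  equivalence (Corollary~\ref{final}).
\end{itemize}

\section{Admissible extensions} \label{sec-adm}
\subsection{General type}
We write $\tl F$ for the algebraic closure of $F$. ``Independent'' means
algebraically independent. A finite tuple is \emph{of general type over
$F$} if its locus over $\tl F$ is of general type; points count as
varieties of general type. Any tuple $a$ can be made of general type over
$F$ by appending elements algebraic over $F(a)$, since every variety has a
finite cover of general type.

An extension $M/F$ is \emph{admissible}, written $F \le M$, if every tuple
from $M$ of general type over $F$ lies in $F$. Admissible extensions are
regular. A geometrically integral $F$-variety $V$ is admissible if
$F \le F(V)$.

\begin{fact}[{\cite[3.2, 3.3, 4.4, 4.5, 4.6]{new}}] \label{basic}
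  ~
  \begin{enumerate}
  \item A tuple of general type over $F$ is of general type over any
    extension of $F$. If $b$ is of general type over $F$ and $a$ is of
    general type over $F(b)$, then $(a,b)$ is of general type over $F$.
  \item The relation $\le$ is transitive, and a directed union of
    admissible extensions of $F$ is admissible. If $F \le M$ and $A$ is a
    subfield of $M$, then $A \cap F \le A$.
  \item (Base change.) If $M$ and $F'$ are linearly disjoint over $F$,
    then $F \le M$ if and only if $F' \le MF'$.
  \item Admissibility is a constructible condition in families of
    varieties.
  \end{enumerate}
\end{fact}

A \emph{Lang formula} is a quantifier-free ring formula $\psi(x;y)$ such
that $\psi(a;c)$ always implies that $a$ is of general type over $\Qq(c)$.

\begin{fact} \label{lang}
  If $a$ is of general type over $\Qq(c)$, then $\psi(a;c)$ holds for some
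  Lang formula $\psi$. Hence the pairs $F \le M$ form an elementary class.
\end{fact}
This is a form of \cite[Corollary~3.6, Proposition~5.2]{new}. Indeed, take
$d$ algebraic over $c$ with $(c,d)$ of general type over $\Qq$. By the
cited corollary, $(a,c,d)$ satisfies a formula all of whose solutions are
of general type over $\Qq$. Taking the disjunction of its conjugates, we
may assume that it is over $\Qq$. Strengthen it to imply that $d$ is
algebraic over $c$, and eliminate $d$ in the theory of algebraically
closed fields.

\begin{fact} \label{geom}
  Work over an algebraically closed field $C$.
  \begin{enumerate}
  \item If $Y$ is of general type, then $\Bir(Y)$ is finite. A given
    function field has only finitely many subfields over $C$ that are
    function fields of varieties of general type
    \cite[Corollary~1.4]{HM}.
  \item If $Y$ is of general type and $\dim Y \ge 2$, then $\Sym^n Y$ is
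    of general type \cite{AA}.
  \item Let $X \to B$ be a family whose geometric generic fiber $Y$ is
    integral, positive-dimensional, and of general type. For all large
    $n$, the fibered power $X^n_B$ dominates a variety $Z_n$ of general
    type such that $[C(X^n_B) : C(B)C(Z_n)] \le |\Bir(Y)|$.
  \end{enumerate}
\end{fact}
Part (3) is Abramovich's fibered power theorem \cite{Abr}. The map to
$Z_n$ is the $n$-pointed birational moduli map, which identifies two
general points of $Y^n$ only if they lie in the same $\Bir(Y)$-orbit.

\subsection{Finiteness}
\begin{lemma} \label{bounded}
  For each Lang formula $\psi(x;y,z)$ and each $d$, there is $n$ with the
  following property. Suppose that $F(a)/F$ is regular, the locus of $a$
  has degree at most $d$, and $c$ is a tuple from $F$. Then every solution
  of $\psi(x;a,c)$ in $F(a)$ is given by rational functions of $a$ over
  $F$ of degree at most $n$.
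\end{lemma}
\begin{proof}
  It suffices to show that $E(a) \le \prod F_s(a_s)$ for any ultraproduct
  of such extensions, where $E = \prod F_s$. Choose a transcendence basis
  among the coordinates of $a$. Transitivity and base change reduce us to
  proving $E(t) \le \prod F_s(t)$ for one variable $t$. We may assume that
  each $F_s$ is algebraically closed.

  Elements algebraic over $E(t)$ have bounded degree as rational
  functions, so they lie in $E(t)$. Suppose $w$ is of general type over
  $E(t)$ and not algebraic. Take a curve $X$ of genus $2$ over $\tl\Qq$,
  with generic point $x$ algebraic over $t$. The locus $Y$ of $(x,w)$ over
  $E$ is of general type and has dimension at least $2$. Substituting three
  independent generic points for $x$ gives an $S_3$-equivariant embedding
  of $E(Y^3)$ into $\prod F_s(X^3)$. Hence
  \[ E(\Sym^3 Y) \subseteq \prod F_s(\Sym^3 X) = \prod F_s(J)(u), \]
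  where $J$ is the Jacobian of $X$ and $u$ is a variable. By
  Fact~\ref{lang}, $\prod F_s(J) \le \prod F_s(J)(u)$. So
  Fact~\ref{geom}(2) gives $E(\Sym^3 Y) \subseteq \prod F_s(J)$. This is
  absurd, as $u \in E(\Sym^3 Y)$.
\end{proof}

\begin{lemma} \label{fingen}
  Let $M \le N$, let $b$ be a tuple from $N$, and let $\psi$ be a Lang
  formula. The solutions in $N$ of the formulas $\psi(x;b,c)$, for $c$
  from $M$, generate a finitely generated extension of $M$.
\end{lemma}
\begin{proof}
  By base change, assume that $M$ is algebraically closed. If the lemma
  fails, there are solutions $x_l$ with parameters $c_l$ such that
  $x_l \notin M(b,x_{<l})$. Pass to an elementary extension of the pair,
  and make $(c_l,x_l)_{l < \omega+\omega}$ indiscernible over $b$. After
  appending algebraic elements and extracting again, each $c_l$ is of
  general type over $\Qq$. Add to $b$ the canonical base of the sequence in
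  the sense of algebraically closed fields; this is a finite tuple from
  the field generated by $b$ and the first $\omega$ terms. Discard those
  terms. The remaining ones are independent generic points of a variety
  $Y$ of general type over $\tl\Qq(b)$.

  Apply Fact~\ref{geom}(3) over $\tl\Qq$. The field $\tl\Qq(Z_n)$ lies in
  $N$, and hence in $M$. So the degrees $[M(b,x_1,\ldots,x_n):M(b)]$ are
  bounded, a contradiction.
\end{proof}

\begin{corollary} \label{fincor}
  Let $M \le N$ and let $b$ be a tuple from $N$.
  \begin{enumerate}
  \item The tuples from $N$ of general type over $M(b)$ generate a
    countably generated extension of $M$. In particular, an admissible
    extension of finite transcendence degree is countably generated.
  \item For each Lang formula $\psi$, there are an integer $n$ and a tuple
    $b'$ from $N$ with the following property. If $M'$ is linearly
    disjoint from $N$ over $M$ and $c$ is from $M'$, then each solution of
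    $\psi(x;b,c)$ in $NM'$ is given by rational functions of $b'$ over
    $M'$ of degree at most $n$.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Part (1) holds because there are countably many Lang formulas. For (2),
  apply Lemma~\ref{fingen} to $\Omega \le N\Omega$, where $\Omega$ is
  algebraically closed of infinite transcendence degree over $M$. We get
  $b' \supseteq b$ with all solutions in $\Omega(b')$. Every finitely
  generated $M'$ embeds in $\Omega$, so the solutions in $NM'$ lie in
  $M'(b')$. Now use Lemma~\ref{bounded}.
\end{proof}

\subsection{Descent}
In this subsection $A$ and $P$ are algebraically closed subfields of a
common field, independent over $A \cap P$.

\begin{lemma} \label{descent}
  Let $F_0 \subseteq A$ be algebraically closed. Let $z$ be a tuple from
  $AP$ that is of general type over $F_0$ and independent from $A$ over
  $F_0$. Then $F_0(z) = F_0(z')$ for some tuple $z'$ from $P$ that is
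  independent from $A$ over $F_0 \cap P$.
\end{lemma}
\begin{proof}
  Put $A_0 = A \cap P$, and take $p$ from $P$ with $z \in A(p)$. By
  Fact~\ref{geom}(1), the subfield $A(z)$ of $A(p)$ has finitely many
  conjugates under $\Aut(A/A_0)$. It is therefore defined over $A_0$; that
  is, $A(z) = A(z_0)$ with $z_0 \in A_0(p)$.

  For large $m$, the $m$-canonical maps of $F_0(z)/F_0$ and $A_0(z_0)/A_0$
  are birational, and their images are projectively equivalent over $A$.
  Their common orbit in the Chow variety is defined over both $F_0$ and
  $A_0$, so it has a member $Y$ defined over $F_0 \cap P$. We obtain
  generic points $z'$ and $z''$ of $Y$ with $F_0(z') = F_0(z)$ and
  $A_0(z'') = A_0(z_0)$. They differ by an element of $\Bir(Y_A)$. This
  group is finite, so its elements are defined over $F_0 \cap P$. Thus
  $z'$ is from $P$.
\end{proof}

\begin{corollary} \label{descor}
  Let $F$ be algebraically closed and independent from $A$ over
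  $F \cap A$. Then $F \cap P$ is independent from $A$ over
  $F \cap A \cap P$. Moreover, any tuple $z$ from $F \cap AP$ of general
  type over $(F \cap A)(F \cap P)$ lies in $(F \cap A)(F \cap P)$.
\end{corollary}
\begin{proof}
  The canonical base of $F \cap P$ over $A$ lies in both $A \cap P$ and
  $F \cap A$. For the second statement, choose $y$ from $F \cap P$, of
  general type over $F \cap A \cap P$, such that $z$ is of general type
  over $(F \cap A)(y)$. Apply Lemma~\ref{descent} to $(y,z)$.
\end{proof}

\section{The tower} \label{sec-tower}
\subsection{Construction}
As in \cite[Section~2.2]{new}, the \emph{admissible closure} of a field
$P$ is $L = \bigcup_{\nu<\omega} L_\nu$, where $L_0 = P$ and $L_{\nu+1}$
is obtained from $L_\nu$ by adjoining independent generic points of all
admissible $L_\nu$-varieties. By Fact~\ref{basic} we have $P \le L$, and
$L_\nu(a) \le L$ for each of these generic points $a$.

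Let $\Kk_0 = \tl\Qq$. For odd $j$, let $\Kk_j$ be the admissible closure
of $\Kk_{j-1}$. For even $j > 0$, let $\Kk_j$ be the field of Puiseux
series over $\Kk_{j-1}$, and let $\mathfrak{n}_j$ be the set of series of
positive valuation. Put
\[ \Kk = \bigcup_j \Kk_j, \qquad
   R_i = \Kk_i + \sum_{j > i,\ j \text{ even}} \mathfrak{n}_j. \]
By induction on $j \ge i$, the ring $R_i \cap \Kk_j$ is a henselian local
ring with residue field $\Kk_i$, integrally closed in $\Kk_j$. So $R_i$ is
a henselian local ring with residue field $\Kk_i$, integrally closed in
$\Kk$.

\begin{proposition} \label{algebra}
  The field $\Kk$ is Hilbertian and large, and is the fraction field of
  $R_0$.
\end{proposition}
\begin{proof}
  For even $j>0$, every element of $\Kk_j$ is a ratio of elements of
  $\mathfrak{n}_j$. So $\Kk$ is the fraction field of the henselian local
  domain $R_0 \ne \Kk$, and is large by Pop's theorem \cite{Pop}.

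  Let $f_1,\ldots,f_n \in \Kk(T)[Y]$ be irreducible, and take an odd $j$
  such that they are defined over $\Kk_{j-1}$. There is a transcendental
  $t$ with $\Kk_{j-1}(t) \le \Kk_j$. Then $\Kk_{j-1}(t)$ is relatively
  algebraically closed in $\Kk$, so each $f_s(t,Y)$ is irreducible over
  $\Kk$. Varying $j$ gives infinitely many such $t$.
\end{proof}

By Chevalley's extension theorem and compactness, there are valuation
rings $W_1 \subseteq W_3 \subseteq \cdots$ of $\Kk$ such that $W_j$
dominates $R_j$. These are auxiliary, and will be used only in
Section~\ref{sec-count}. Form the two-sorted structure consisting of $\Kk$
and $(\omega,<,\text{parity})$, with relations for the families $(R_i)$
and $(W_j)$ and for the stages $L_\nu$ of all the admissible closures. Let
$\Mm$ be a monster model of its theory, chosen so that its reducts are
also strongly homogeneous. Sets of size $2^{\aleph_0}$ are small.

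Let $K$ be the field of $\Mm$ and $I$ its ordered index set. Let $\mm_i$
be the maximal ideal of $R_i$, and $\pi_i : R_i \to K_i$ the residue map.
For $i<j$ we have $\mm_j \subseteq \mm_i \subseteq R_i \subseteq R_j$. We
also write $R_i$ and $\pi_i$ for the induced ring and map in $K_j$. The
field $K_0$ is algebraically closed. If $j$ is odd, then
$\mm_{j-1} = \mm_j$ and $K_{j-1} \le K_j$. If $j>0$ is even, then
$R_{j-1}$ is a non-trivial henselian valuation ring of $K_j$ with
divisible value group.

Let $\tl R_i$ be the integral closure of $R_i$ in $\tl K$. It is local,
with maximal ideal $\tl\mm_i$ and residue field $\tl K_i$. The
\emph{level} $\ell(x)$ of $x \in \tl K$ is the least $i$ with
$x \in \tl R_i$. It exists because non-empty definable subsets of $I$ have
minima. For a subfield $F$ of $\tl K$ or $\tl K_j$, we write
\[ F_i = \pi_i(F \cap \tl R_i), \]
and the \emph{levels of $F$} are the levels of its elements. Let
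$G = \Gal(K)$, and let $G_i$ be the kernel of $G \to \Gal(K_i)$. By
definability, the image of $G_i$ in a finite quotient of $G$ changes only
finitely often, and each change occurs between $j-1$ and $j$ for some odd
$j$.

\begin{lemma} \label{least}
  If $F$ is a subfield of $\tl K$ or $\tl K_j$ of finite transcendence
  degree, then there is a least $k$ with $F \subseteq \tl R_k$.
\end{lemma}
\begin{proof}
  Let $x$ be a transcendence basis, and let $k_0$ be the largest level of
  a coordinate of $x$. For $k \ge k_0$, the primes
  $\{p \in \Qq[T] : p(x) \in \tl\mm_k\}$ form a finite chain, and
  $F \subseteq \tl R_k$ exactly when the prime is zero. If they are all
  zero, take $k_0$. Otherwise take $\ell(1/p(x))$, where $p \ne 0$ belongs
  to the smallest non-zero prime.
\end{proof}

\begin{lemma} \label{rich}
  Let $j$ be odd, let $C \subseteq K_j$ be a small subfield, and let $V$
  be an admissible $C$-variety. Then $V$ has a $K_j$-point $a$ that is
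  generic over $CK_{j-1}$. If $CK_{j-1} \le K_j$, we can arrange
  $CK_{j-1}(a) \le K_j$.
\end{lemma}
\begin{proof}
  By saturation, $CK_{j-1}$ lies in some stage $L_\nu$ of $K_j$. By
  Lemma~\ref{bounded}, there is a partial type saying that $a$ is generic
  on $V$ over $L_\nu$ and $L_\nu(a) \le K_j$. By the construction and
  Fact~\ref{basic}(4), it is finitely satisfiable. If $CK_{j-1} \le K_j$,
  then $CK_{j-1}(a) \le L_\nu(a)$ by base change.
\end{proof}

For a valued field $F$ with maximal ideal $\mm$, let
$\RV(F) = F^\times/(1+\mm)$. An \emph{$\RV$-embedding} is a group
embedding that induces a field embedding of residue fields and an order
embedding of value groups.

\begin{fact}[\cite{Bas, Kuh}] \label{rv}
  Let $C \subseteq F$ be valued fields of residue characteristic $0$, and
  let $F'$ be an $|F|^+$-saturated henselian extension of $C$. Every
  $\RV$-embedding $\RV(F) \to \RV(F')$ over $\RV(C)$ is induced by a
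  valued field embedding over $C$.
\end{fact}

\begin{remark} \label{tame}
  In residue characteristic $0$, an automorphism of a valued field that
  has finite orbits and acts trivially on $\RV$ is trivial. Otherwise,
  subtract from a moved element the average of its orbit. The resulting
  orbit has sum zero, although its members have the same image in $\RV$.
\end{remark}

\subsection{Closed subfields}
\begin{definition}
  A small subfield $A \subseteq K$ is \emph{closed} if:
  \begin{enumerate}
  \item[(C1)] $A$ is relatively algebraically closed in $K$.
  \item[(C2)] For odd $j$, the fields $A_j$ and $K_{j-1}$ are linearly
    disjoint over $A_{j-1}$, and $A_jK_{j-1} \le K_j$.
  \item[(C3)] For every $k$, any element of $G$ acting trivially on
    $\tl A_k$ agrees on $\tl A$ with an element of $G_k$.
  \end{enumerate}
\end{definition}
By Hensel's lemma, (C1) implies that $A_k$ is relatively algebraically
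closed in $K_k$ and that $(\tl A)_k = \tl{A_k}$. Condition (C3) says that
an element of $\Gal(K_k)$ that is trivial on $\tl A_k$ lifts to an element
of $G$ that is trivial on $\tl A$. For even $j>0$ we have $G_{j-1} = G_j$,
so (C3) also implies that $A_j$ has divisible value group.

\begin{lemma} \label{models}
  The field $A$ of a small elementary submodel of $\Mm$ is closed.
\end{lemma}
\begin{proof}
  Condition (C1) and linear disjointness follow from elementarity. If $j$
  is not a level of $A$, then $A_j = A_{j-1}$ and (C2) is trivial.
  Otherwise, fix $b$ from $A_j$ and a Lang formula $\psi$. By
  Lemma~\ref{fingen} and saturation, there is $b'$ such that all solutions
  of $\psi(x;b,c)$, for $c$ from $K_{j-1}$, are rational functions of $b'$
  over $K_{j-1}$ of bounded degree. By elementarity we can take $b'$ from
  $A_j$. This gives (C2). Finally, let $E/A$ be finite Galois. The levels
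  where the image of $G_k$ in $\Gal(E/A)$ changes belong to the submodel.
  So do polynomials with unit discriminant that generate the corresponding
  unramified subextensions. This gives (C3).
\end{proof}

For the rest of this section, $\Mm'$ is a copy of $\Mm$ with the same
$(I,<,\text{parity})$. Primes denote objects of $\Mm'$.

\begin{lemma} \label{transfer}
  Let $A$ be closed, and let $A \to A' \subseteq K'$ be a level-preserving
  isomorphism. If $A'$ satisfies (C2), then $A'$ is closed.
\end{lemma}
\begin{proof}
  Let $E/A$ be finite Galois with group $\Delta$, and let $E'/A'$ be its
  copy. Let $\Delta_i$ be the inertia group over the henselian local ring
  $A \cap R_i$, and let $E_i$ and $E'_i$ be the residue fields of the
  integral closures. By (C3), $\Delta_i$ is the image of $G_i$, so it
  changes only at finitely many odd $j$. Let
  $\Delta'_i \subseteq \Delta_i$ be the image of $G'_i$.

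  At such a $j$, condition (C2) for $A'$ gives
  \[ E'_j \cap K'_j\tl K'_{j-1} = E'_j \cap A'_j\tl A'_{j-1}
     = A'_jE'_{j-1}. \]
  Therefore $\Delta_{j-1} = \Delta_j\Delta'_{j-1}$. By downward induction
  over the finitely many changes, $\Delta'_i = \Delta_i$ for all $i$. As
  $A_0$ is algebraically closed, $\Delta_0 = \Delta$. This gives (C1) and
  (C3) for $A'$.
\end{proof}

\subsection{Extending embeddings}
Fix closed subfields $A \subseteq B$ of $K$, a closed $A' \subseteq K'$,
and a level-preserving isomorphism $f : A \to A'$. Extend $f$ to the
algebraic closures, and write $f$ also for the induced maps on residue
fields. Put $D_j = \tl A_jK_j$ and $D'_j = \tl A'_jK'_j$. The group
$\Gal(A_j)$ acts on both, with fixed fields $K_j$ and $K'_j$. By (C3),
$(D_j)_k = D_k$ for $k \le j$.

If $F \subseteq D_j$ is a $\Gal(A_j)$-stable subfield, write
$F^A = F \cap \tl A_j$. A \emph{morphism} on $F$ is an equivariant
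embedding $F \to D'_j$ that agrees with $f$ on $F^A$. For example, an
embedding $B_j \to K'_j$ extending $f$ is the same thing as a morphism on
$\tl A_jB_j$.

\begin{lemma} \label{even}
  Let $j>0$ be even, and let $F$ be a small, stable, relatively
  algebraically closed subfield of $D_j$. Every morphism $h_1$ on
  $F_{j-1}$ is induced by a valuation-preserving morphism on $F$.
\end{lemma}
\begin{proof}
  Fix an order embedding $v(F) \to v(K'_j)$ extending the one given by
  $f$. The maps $h_1$ and $f$ define an equivariant map on the subgroup
  $F_{j-1}^\times\RV(F^A)$ of $\RV(F)$. The quotient $v(F)/v(F^A)$ is
  torsion-free, since $F^A$ is algebraically closed. For $y \in F^\times$,
  the map $\sigma \mapsto h_1\pi_{j-1}(\sigma y/y)$ is a cocycle. By
  Hilbert's Theorem 90 for $D'_{j-1}/K'_{j-1}$, some element of
  $\RV(D'_j)$ has this cocycle. Multiplying by an element of $K'_j$, we
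  can give it the prescribed value. Do this for a basis of each finitely
  generated subgroup of $v(F)/v(F^A)$. Saturation then yields an
  equivariant $\RV$-embedding $\rho : \RV(F) \to \RV(D'_j)$.

  By Fact~\ref{rv}, there is an embedding $F \cap K_j \to K'_j$ that
  induces $\rho$ and agrees with $f$ on $F \cap A_j$. By the same fact it
  extends to $h : F \to \tl K'_j$ inducing $\rho$. This extension is
  unique by Remark~\ref{tame}, and hence equivariant. The same uniqueness
  shows that $h = f$ on $F^A$.
\end{proof}

For odd $j$, let $\Sigma_j$ be the following partial type, imposed on an
embedding $B_j \to K'_j$:
\begin{itemize}
\item Tuples that are linearly independent over $B_{j-1}$ have images that
  are linearly independent over $K'_{j-1}$.
\item For each $b$ and $\psi$, fix $b'$ and $n$ as in
  Corollary~\ref{fincor}(2) for $B_{j-1} \le B_j$. All solutions in $K'_j$
  of $\psi(x;b,c)$, for $c$ from $K'_{j-1}$, are given by rational
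  functions of $b'$ over $K'_{j-1}$ of degree at most $n$.
\end{itemize}
This type implies (C2) at $j$ for the image.

\begin{lemma} \label{odd}
  Let $j$ be odd. Any embedding $B_{j-1} \to K'_{j-1}$ extending $f$
  extends to an embedding $B_j \to K'_j$ that extends $f$ and satisfies
  $\Sigma_j$.
\end{lemma}
\begin{proof}
  By linear disjointness we get an embedding of $C = A_jB_{j-1}$, with
  image $C'$, say. We have $C = B_j \cap A_jK_{j-1} \le B_j$. By
  Lemma~\ref{rich}, each finitely generated subextension of $B_j/C$ has a
  copy $C'(a)$, generic over $C'K'_{j-1}$, with $C'K'_{j-1}(a) \le K'_j$.
  Such a copy satisfies every formula of $\Sigma_j$ that mentions only its
  elements. Now use saturation.
\end{proof}

There may be infinitely many levels between $i$ and $j$, so these two
lemmas cannot simply be iterated. The next lemma crosses such an interval.
A map $h$ at level $j$ \emph{lies over} a map $g$ at level $i$ if it sends
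elements of $\tl R_i$ into $\tl R'_i$ and $\pi_i h = g\pi_i$ on these
elements.

\begin{lemma} \label{cross}
  Let $i<j$ with $j$ even. Over any embedding $g : B_i \to K'_i$ extending
  $f$, there lies an embedding $B_j \to K'_j$ extending $f$.
\end{lemma}
\begin{proof}
  Fix $i$ and $g$, regard $g$ as a morphism on $\tl A_iB_i$, and let
  $j \ge i$ vary. A \emph{piece} at level $j$ is a stable, relatively
  algebraically closed subfield $F \subseteq D_j$ of finite transcendence
  degree, contained in $\tl B_j$. It is \emph{free} if it is independent
  from $\tl A_j$ over $F^A$. A \emph{solution} for $F$ is a morphism on
  $F$ lying over $g$. Put $n(F) = \td(F/F^A)$. A piece that is not free
  lies in a free piece with smaller $n$: adjoin finitely many elements of
  $\tl A_j$.

  \begin{claim} \label{perturb}
    Suppose $j = i$ or $j$ is even. If a free piece $F$ has a solution,
    then it has one that extends to a morphism on $F\tl A_j$.
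  \end{claim}
  \begin{proof}
    For $j = i$, use $g$. Otherwise, let $h_0$ be a solution. The field $F$
    is a directed union of stable, smooth, finitely generated
    $F^A$-algebras $C$. The algebra $C \otimes_{F^A} \tl A_j$ descends to
    a smooth geometrically integral $A_j$-variety, on which $h_0$ gives a
    $K'_j$-point. As $K'_j$ is henselian, the $K'_j$-points in any
    neighborhood of this point are Zariski dense. By saturation there is a
    morphism $h$ on $F\tl A_j$ with $h(x) - h_0(x) \in \tl\mm'_{j-1}$ for
    all $x \in F$.
  \end{proof}

  Every finite tuple from $B_j$ lies in a free piece. By the claim and
  saturation, it suffices to show that every piece has a solution. We use
  induction on the pair $(n(F),\td F)$, ordered lexicographically.

  Let $k \ge i$ be least with $F \subseteq \tl R_k$ (Lemma~\ref{least}).
  The relative algebraic closure of $F_k$ in $D_k$ is a piece whose pair
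  is no larger. A solution for it gives one for $F$, as follows. Choose a
  coefficient field of $R'_k$ in $K'_j$ that contains $f(F \cap A_j)$. Its
  algebraic closure contains $f(F^A)$ and gives a Galois-equivariant
  section of $\pi_k$, with which we compose. If $k=i$ we are done. So we
  may assume that $j>i$, that $F \not\subseteq \tl R_{j-1}$, and that $F$
  is free. Then $\td F_{j-1} < \td F$.

  Suppose $j$ is even. Then $F_{j-1}$ is a piece by Hensel's lemma, and
  $n(F_{j-1}) \le n(F)$ by Abhyankar's inequality. Apply the induction
  hypothesis and Lemma~\ref{even}.

  Suppose $j$ is odd, so that $F_{j-1} = F \cap D_{j-1}$. Apply
  Corollary~\ref{descor} to $\tl F$, $\tl A_j$, and $\tl K_{j-1}$. It
  shows that $F_{j-1}$ is a free piece with $n(F_{j-1}) \le n(F)$. It also
  shows that
  \[ F^AF_{j-1} \le F. \]
  Indeed, a tuple from $F$ of general type over $F^AF_{j-1}$ lies in
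  $\tl A_jK_{j-1}$, by (C2) and base change. So it lies in
  $F^A\tl F_{j-1} \cap D_j = F^AF_{j-1}$. By induction and
  Claim~\ref{perturb}, $F_{j-1}$ has a solution that extends to
  $F_{j-1}\tl A_{j-1}$. By linear disjointness it extends further to
  $F_{j-1}\tl A_j$. Base change gives $F_{j-1}\tl A_j \le F\tl A_j$, and
  the extension of the fixed fields of $\Gal(A_j)$ is then admissible too.
  By Lemma~\ref{rich} and saturation, the embedding of the smaller fixed
  field into $K'_j$ extends to the larger one. Tensoring with $\tl A_j$
  gives a solution for $F$, because $F \cap \tl R_i \subseteq F_{j-1}$.
\end{proof}

\begin{theorem} \label{qe}
  Let $f : A \to A'$ be an isomorphism between closed subfields of $K$.
  Suppose that $\ell \circ f = \tau \circ \ell$ for some automorphism
  $\tau$ of $(I,<,\mathrm{parity})$. Then $f$ is a partial elementary map
  of $(K,+,\cdot,R_0)$.
\end{theorem}
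\begin{proof}
  Rename the levels of the target by $\tau$, so that $f$ preserves levels.
  By Lemma~\ref{models} and back-and-forth, it suffices to extend $f$ to
  any closed $B \supseteq A$, preserving levels and with closed image. By
  Lemma~\ref{transfer}, we need a level-preserving embedding of $B$ over
  $f$ whose residue maps satisfy $\Sigma_j$ at the odd levels $j$ of $B$.
  (At other levels (C2) is trivial.) This is a small partial type.

  For a finite fragment of it, choose a finite set $J$ of odd levels such
  that the fragment mentions only levels in $\{0\} \cup J \cup (J+1)$.
  Start with an embedding $B_0 \to K'_0$ extending $f$. Take the $j \in J$
  in increasing order. Use Lemma~\ref{cross} to reach $j-1$ if necessary,
  then Lemma~\ref{odd} to reach $j$, and then Lemma~\ref{even} to reach
  $j+1$. The last two steps preserve non-membership, as well as
  membership, in the ring one level down. Finally, cross to a higher even
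  level $t$ with $B \subseteq R_t$, and lift to $K'$ through a coefficient
  field of $R'_t$ containing $A'$. The resulting embedding satisfies the
  fragment.
\end{proof}

\section{Counting types} \label{sec-count}
\subsection{Patches}
A linear order is \emph{short} if it embeds neither $\omega_1$ nor its
reverse. Fix an elementary submodel of $\Mm$ of size $2^{\aleph_0}$, with
field $U$ and index set $I(U)$. Assume that $I(U)$ and the value group of
$W_1 \cap U$ are short.

Extend the $W_j$ to a chain of valuation rings of $\tl K$. The residue
field of $W_j$ contains $\tl K_j$. Let $\Omega_j$ be the residue field of
$W_j \cap \tl U$. By elementarity,
\begin{equation} \label{indep}
  \Omega_j \text{ is independent from } \tl K_j \text{ over } \tl U_j
  \quad \text{for odd } j \in I(U).
\end{equation}

\begin{lemma} \label{recover}
  Let $X \subseteq \tl K$ be a subfield and $k \in I$. Let
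  $Y \subseteq X$ be such that $X_j$ is algebraic over
  $\pi_j(Y \cap \tl R_j)$ for all $j \ge k$. Then $y \in X$ lies in
  $\tl R_k$ if and only if:
  \begin{itemize}
  \item $y \in W_j$ for all odd $j \ge k$, and
  \item for all odd $j>k$, the $W_j$-residue of $y$ is algebraic over the
    $W_j$-residues of $Y \cap \tl R_{j-1}$.
  \end{itemize}
\end{lemma}
\begin{proof}
  The conditions are clearly necessary. Suppose $j = \ell(y) > k$. If $j$
  is even, then $y \notin W_{j-1}$, because $W_{j-1}$ and $\tl R_{j-1}$
  induce the same valuation ring on $\tl K_j$. If $j$ is odd, then
  $\pi_j(y) \notin \tl K_{j-1}$, and the second condition fails.
\end{proof}

A \emph{patch} is a field $X = \tl{U(b)}$, where $b$ is a finite tuple
from $K$. Write $e = \td(X/\tl U)$ and $d(k) = \td(X_k/\tl U_k)$. A
\emph{basis at $k$} is a tuple from $X \cap R_k$ whose residues form a
transcendence basis of $X_k/\tl U_k$. Two elements $k,k' \in I$ are
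\emph{equivalent} if $X \cap \tl R_k = X \cap \tl R_{k'}$.

\begin{lemma} \label{patch}
  Let $X$ be a patch.
  \begin{enumerate}
  \item A basis at $i$ has independent residues over $\tl U_j$ for all
    $j \ge i$. So $d$ is non-decreasing, and $d(k)=e$ for large $k$.
  \item If $j \notin I(U)$ is a level of $X$, then $d(j-1)<d(j)$. So the
    equivalence classes form a short order.
  \item Some countable $Y_0 \subseteq X \cap K$ contains a basis at every
    $k \in I$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  For (1), suppose that the monomials in the basis satisfy a linear
  relation over $\tl U_j$ for some $j \ge i$. Normalize one coefficient to
  be $1$. Choose $j$ and the relation with minimal support, and then so
  that the field $C$ generated by the coefficients has minimal
  transcendence degree. Taking residues, we may assume that $j \ge i$ is
  least with $C \subseteq \tl R_j$. Then $j>i$. If $j$ is odd, (C2) and
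  minimality of the support give $C \subseteq \tl U_{j-1}$, a
  contradiction. If $j$ is even, rescaling and taking residues gives a
  relation at $j-1$ with smaller support or smaller transcendence degree.
  Finally, $X \subseteq \tl R_k$ for large $k$, by saturation.

  In (2) we have $\tl U_j \subseteq \tl R_{j-1}$. If $d(j-1) = d(j)$, then
  by (1) $X_j$ is algebraic over a subfield of $\tl R_{j-1}$, so $j$ is
  not a level of $X$. For (3), take bases at a countable coinitial set of
  classes in each of the finitely many fibers of $d$.
\end{proof}

\subsection{Automorphisms of a patch}
Fix a patch $X$ and a set $Y_0$ as above. Let $S = \{k : d(k)=e\}$, a final
segment of $I$. Let $N_k$ be the group of automorphisms of $X$ induced by
elements of $G_k$ that are trivial on $\tl U$.

\begin{lemma} \label{gauss}
  Let $k \in S$, and let $x$ be a basis at $k$. Let $\sigma$ be an
  automorphism of $X$ over $\tl U(x)$ that preserves $\tl R_j$ for all
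  $j \ge k$ and is trivial on $X_k$. Then $\sigma \in N_k$.
\end{lemma}
\begin{proof}
  Let $j \ge k$, let $C \subseteq \tl U_j$ be algebraically closed of
  finite transcendence degree, and let $F = \tl{C(\pi_jx)}$. Consider an
  automorphism $\sigma$ of $F$ over $C(\pi_j x)$ that preserves the rings
  between levels $k$ and $j$ and is trivial on $F_k$. By compactness, it
  suffices to show that any such $\sigma$ is induced by an element of
  $G_k$ trivial on $\tl U$. We use induction on $\td C$.

  If $C \subseteq \tl R_{j'}$ with $k \le j' \le j$, then
  $F \subseteq \tl R_{j'}$, and we may pass to level $j'$. So assume that
  $j>k$ and $C \not\subseteq \tl R_{j-1}$. We have
  $F_{j-1} = \tl{C_{j-1}(\pi_{j-1}x)}$. For even $j$ this holds because
  $C(\pi_jx)$ carries the Gauss valuation, and for odd $j$ it follows from
  Corollary~\ref{descor}. By induction, we may assume that $\sigma$ is
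  trivial on $F_{j-1}$.

  If $j$ is even, then $v(F) = v(C)$, and $\sigma$ is trivial by
  Remark~\ref{tame}. If $j$ is odd, then (C2) and Corollary~\ref{descor}
  give $F \cap \tl U_jK_j\tl K_{j-1} = CF_{j-1}$. So $\sigma$ extends to
  an automorphism of $\tl K_j$ over $\tl U_jK_j\tl K_{j-1}$, which we lift
  to $G$ using (C3).
\end{proof}

The next lemma says that only countably much information is lost at the
lower end of $S$.

\begin{lemma} \label{boundary}
  Suppose $S \ne I$. There is a countable $Y_1 \subseteq X$ with the
  following property. Any level-preserving automorphism $\sigma$ of $X$
  that is trivial on $\tl U(Y_1)$, and on $X_k$ for all $k \notin S$,
  belongs to $N_k$ for all $k \notin S$.
\end{lemma}
\begin{proof}
  We always take $Y_1 \supseteq Y_0$. There are four cases.

  \emph{Case 1: $S$ has a least class, containing no level of $X$.} Take
  $k$ in this class. Every element of $X \cap \tl R_k$ has level outside
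  $S$, so $\sigma$ is trivial on $X_k$. Apply Lemma~\ref{gauss}.

  \emph{Case 2: $S$ has an even least element $j$.} Put in $Y_1$ lifts of
  elements whose values generate the countable group $v(X_j)/v(\tl U_j)$.
  Then $\sigma$ is trivial on $X_j$ by Remark~\ref{tame}. Apply
  Lemma~\ref{gauss}.

  \emph{Case 3: $S$ has an odd least element $j$.} Let
  $E = X_j \cap \tl U_jK_j\tl K_{j-1}$. By (C2) and
  Corollary~\ref{descor}, $\tl U_jX_{j-1} \le E$. This extension is
  countably generated, by Corollary~\ref{fincor}(1). Put lifts of
  generators in $Y_1$. Then $\sigma$ fixes $E$, so by (C3) it agrees on
  $X_j$ with an element of $N_{j-1}$. Apply Lemma~\ref{gauss} to the
  quotient.

  \emph{Case 4: $S$ has no least class.} The levels of $X$ in $S$ are then
  coinitial in $S$, and they belong to $I(U)$ by Lemma~\ref{patch}(2). So
  the set $S^\circ$ of odd elements of $S \cap I(U)$ is coinitial in $S$.
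  Let $\Gamma$ be the group of level-preserving automorphisms of $X$ that
  are trivial on $\tl U(Y_0)$ and on $X_k$ for all $k \notin S$. For
  $k \in S$, Lemma~\ref{gauss} shows that $N_k$ is the kernel of the
  action of $\Gamma$ on $X_k$. Let $X^\flat$ be the common fixed field of
  these $N_k$. It is $\Gamma$-stable. An element of $\Gamma$ fixing
  $X^\flat$ lies in the closure of $\bigcup_{k \in S} N_k$. So it suffices
  to find a countable set whose pointwise stabilizer in $\Gamma$ fixes
  $X^\flat$.

  \begin{claim} \label{invariant}
    Let $k \in S^\circ$. Then $\Gamma$ preserves $W_k \cap X^\flat$. The
    residue field $Z_k$ of this ring is contained in $\Omega_kX_{k-1}$.
    The action of $\Gamma$ on $Z_k$ is induced by its action on $X_{k-1}$
    and the trivial action on $\Omega_k$.
  \end{claim}
  \begin{proof}
    Take a basis $x \subseteq Y_0$ at $k-1$. Let $D$ be the decomposition
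    group of $W_k \cap X$ over $\tl U(x)$. By Lemma~\ref{recover}, $D$
    preserves $\tl R_j$ for $j \ge k$. It maps onto the Galois group of
    the residue field over $\Omega_k(\pi_kx)$. By \eqref{indep}, it
    therefore maps onto $\Gal(X_k/\tl U_k(\pi_kx))$. So each
    $\sigma \in \Gamma$ agrees on $X_k$ with some $\delta \in D$. By
    Lemma~\ref{gauss}, $\delta^{-1}\sigma \in N_k$, and so
    $\sigma = \delta$ on $X^\flat$. Finally, an element of $D$ that is
    trivial on $\Omega_kX_{k-1}$ also preserves $\tl R_{k-1}$, by
    Lemma~\ref{recover}. It then lies in $N_{k-1}$ and fixes $X^\flat$.
    Hence $Z_k \subseteq \Omega_kX_{k-1}$.
  \end{proof}

  Let $W = \bigcap_{k \in S^\circ} W_k$. Let $\Omega \subseteq Z$ be the
  residue fields of $W \cap \tl U$ and $W \cap X^\flat$, and denote
  $W$-residues by bars. The group $\Gamma$ acts on $Z$, fixing $\Omega$.

  \begin{claim} \label{rigid}
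    $\Gamma$ fixes every tuple $z$ from $Z$ of general type over $\Omega$.
  \end{claim}
  \begin{proof}
    A \emph{witness} at $k \in S^\circ$ consists of an algebraically
    closed $C \subseteq \Omega_k$ of finite transcendence degree, and a
    tuple $y$ from $Z_k$ of general type over $C$, such that:
    \begin{itemize}
    \item the valuation induced by $W$ is trivial on $C(y)$;
    \item $\bar y$ is independent from $\Omega$ over $\bar C$, and
      $\Omega(\bar y) = \Omega(z)$.
    \end{itemize}
    These conditions imply that $y$ is independent from $\Omega_k$ over
    $C$. To find a witness, lift $z$ to $X^\flat$ and lift the parameters
    $c$ of its locus to $\tl U$. The ideal of $(c,z)$ over $\Qq$ is
    finitely generated. So for low enough $k \in S^\circ$, the
    $W_k$-residues of the lifts have the same ideal.

    Given a witness, apply Lemma~\ref{descent} to $\Omega_k$ and
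    $X_{k-1}$, using \eqref{indep} and Claim~\ref{invariant}. We get $y'$
    from $X_{k-1}$ with $C(y') = C(y)$. With $C' = C \cap X_{k-1}$, the
    pair $(C',y')$ is again a witness. Its transcendence degree is smaller
    unless $C(y) \subseteq X_{k-1}$. Let $k'$ be least with
    $C'(y') \subseteq \tl R_{k'}$.

    If $k' \in S$, then $k'$ is a level of $X$. It is odd, because $W$ is
    trivial on $C'(y')$. Taking residues gives a witness at $k'$ that is
    not contained in $X_{k'-1}$, and we repeat. The transcendence degree
    drops at each repetition, so eventually $k' \notin S$.

    Now let $\sigma \in \Gamma$, and let $u$ be a coordinate of
    $\sigma y' - y'$. Then $u \in \tl\mm_i$ for all $i \notin S$ with
    $i \ge k'$. So either $u = 0$ or $\ell(1/u) \in S$. In both cases
    $\bar u = 0$. Thus $\sigma$ fixes $\bar y'$, and hence $z$.
  \end{proof}

  Let $Z'$ be generated over $\Omega$ by all the tuples in
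  Claim~\ref{rigid}. Then $Z' \le Z$ by Fact~\ref{basic}(1), so $Z/Z'$ is
  countably generated by Corollary~\ref{fincor}(1). The value group of
  $W \cap X^\flat$ is countable modulo that of $W \cap \tl U$. Put in
  $Y_1$ lifts of generators for both. An element of $\Gamma$ fixing $Y_1$
  is then trivial on $\RV(X^\flat)$, and so on $X^\flat$, by
  Remark~\ref{tame}.
\end{proof}

When $S \ne I$, we use the following notation for induction on $e$. Take
$Y_1$ to be $G$-stable. Choose a non-decreasing sequence $(k_s)_{s<\omega}$
that is cofinal in $I \setminus S$ up to equivalence. Let $X^s$ be the
patch generated by a basis at $k_s$ from $Y_0$. Then $\td(X^s/\tl U) < e$
and $(X^s)_{k_s} = X_{k_s}$.

\begin{proposition} \label{galois}
  There is a countable $Y \subseteq X$ such that every level-preserving
  automorphism $\sigma$ of $X$ that is trivial on $\tl U(Y)$ and on $X_0$
  is induced by an element of $G$.
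\end{proposition}
\begin{proof}
  If $S = I$, use Lemma~\ref{gauss}. Otherwise let $E = K\tl U(Y_1)$. Let
  $Y$ contain $Y_1$ and the sets given by induction for the $X^s$. Each
  field $E \cap KX^s$ is countably generated over $K\tl U$. So we can also
  arrange that it lies in $K\tl U(Y \cap X^s)$.

  For each $s$, some $\tau \in G$ agrees with $\sigma$ on $X^s$. It is
  trivial on $E \cap KX^s$, so we may choose it trivial on $E$. By
  compactness, some $\tau \in G$ that is trivial on $E$ agrees with
  $\sigma$ on every $X_{k_s}$. Apply Lemma~\ref{boundary} to
  $\tau^{-1}\sigma$.
\end{proof}

\subsection{Closed hulls}
A \emph{countable patch} is a field $X' = \tl{U(b)}$ with $b \subseteq K$
countable. Its levels form a short set, by Lemma~\ref{patch}(2). Let
$J_k(X')$ be the kernel of the action of $G$ on $X'_k$. We say that $X'$
\emph{resolves} a closed normal subgroup $H$ of $G$ if
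\[ J_k(X') \subseteq G_kH \quad \text{for all } k \in I. \]
This persists when $X'$ is enlarged. Every open normal subgroup is
resolved by some patch. Indeed, at each of the finitely many levels where
inertia changes, adjoin the coefficients of a polynomial with unit
discriminant that generates the unramified subextension.

\begin{lemma} \label{onemore}
  Suppose a countable patch $X'$ resolves $H$, and $N$ is an open normal
  subgroup of $G$. Then some countable patch resolves $H \cap N$.
\end{lemma}
\begin{proof}
  The groups $H_k = H \cap G_k(H \cap N)$ are monotone in $k$ and take
  finitely many values. Let $T$ be a maximal convex set on which they are
  constant. Call an open normal $H' \supseteq H$ \emph{good} at $k \in T$
  if $H \cap G_k(H' \cap N) = H_k$. By compactness, some $H'$ is good at
  any given $k$, and it is then good at all larger elements of $T$. As
  $H' \cap N$ is open, the set where it is good is either all of $T$, or
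  has a least element $j$ with $j-1 \in T$.

  In the second case, $j$ is a level of $X'$. For otherwise
  $G_{j-1} \subseteq J_{j-1}(X') = J_j(X') \subseteq G_jH$, and so
  \[ G_{j-1} = G_j(H \cap G_{j-1}) \subseteq G_jH_{j-1} = G_jH_j
     \subseteq G_j(H' \cap N). \]
  This would make $H'$ good at $j-1$.

  By shortness, there is a countable family of groups $H'$ with a good
  member at every $k \in I$. Let $X'' \supseteq X'$ resolve all the
  corresponding groups $H' \cap N$. If $H'$ is good at $k$, then
  \[ J_k(X'') \subseteq G_kH \cap G_k(H' \cap N) = G_kH_k
     = G_k(H \cap N). \qedhere \]
\end{proof}

\begin{proposition} \label{resolve}
  For each patch $X$, some countable patch resolves $\Gal(\tl K/KX)$.
\end{proposition}
\begin{proof}
  For $k \in S$, the required inclusion holds for any $X' \supseteq X$.
  Indeed, by (C3) for $U$, an element of $J_k(X)$ can be made trivial on
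  $\tl U$ modulo $G_k$, and then Lemma~\ref{gauss} applies.

  Suppose $S \ne I$. By induction on $e$ and countably many applications
  of Lemma~\ref{onemore}, some $X' \supseteq X$ resolves
  $\Gal(\tl K/KX^s(Y_1))$ for every $s$. Let $k \notin S$ and
  $\tau \in J_k(X')$. For each $s$, the coset $G_k\tau$ has an element
  that is trivial on $\tl U(Y_1)$ and on $X_{k_s}$. By compactness, one
  element works for all $s$. By Lemma~\ref{boundary}, this element agrees
  on $X$ with an element of $G_k$.
\end{proof}

\begin{theorem} \label{hull}
  Let $a$ be a finite tuple from $K$. There are a closed
  $B \supseteq U(a)$ and a countable $b \subseteq B$ such that
  $\tl B = \tl{U(b)}$, and $B$ is the fixed field of the group of
  level-preserving automorphisms of $\tl B$ that are trivial on $U(b)$ and
  on $\tl B_0$.
\end{theorem}
\begin{proof}
  Starting from $a$, close off in $\omega$ steps to obtain a countable
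  patch $\tl B$, the directed union of countably many patches $X$. For
  each of these $X$ we adjoin a countable patch as in
  Proposition~\ref{resolve}. For each of the finitely many odd $j$ with
  $d(j-1)<d(j)$, we also take a basis $x$ at $j$, and adjoin lifts to $K$
  of:
  \begin{itemize}
  \item countably many elements that generate, over $U_jK_{j-1}$, all
    tuples from $K_j$ of general type over $U_jK_{j-1}(\pi_jx)$
    (Corollary~\ref{fincor}(1));
  \item finitely many elements of $K_{j-1}$ that, together with $U_j$,
    define the locus of $\pi_jx$ over $U_jK_{j-1}$.
  \end{itemize}
  Let $B = \tl B \cap K$. It satisfies (C1), and it satisfies (C3) by
  compactness. If $j$ is odd and $d(j-1) = d(j)$, then $X_j$ is algebraic
  over $U_jX_{j-1}$, so $X_j \cap K_j \subseteq U_jK_{j-1}$. Together with
  the adjunctions above, this shows for all odd $j$ that
  $B_jK_{j-1} \le K_j$ and that $B_j$ is independent from $K_{j-1}$ over
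  $B_{j-1}$. As $B_j/B_{j-1}$ is regular, (C2) follows.

  Let $Y$ be a countable $G$-stable subset of $\tl B$ that contains
  generators of the patches $X$ and the sets given for them by
  Proposition~\ref{galois}. Since $K/U$ is regular, $K \cap \tl U(Y)$ is
  countably generated over $U$; write it as $U(b)$. Then $\tl U(Y)/U(b)$
  is Galois, and $G$ maps onto its Galois group. An automorphism $\sigma$
  as in the statement therefore agrees on $\tl U(Y)$ with some
  $\tau \in G$. By Proposition~\ref{galois}, $\tau^{-1}\sigma$ fixes $B$,
  and so does $\sigma$. Conversely, every element of $G$ restricts to such
  an automorphism.
\end{proof}

\subsection{NIP}
\begin{theorem} \label{nip}
  The structure $(\Kk,+,\cdot,R_0)$ is NIP.
\end{theorem}
\begin{proof}
  We first show that there are at most $2^{\aleph_0}$ types over $U$ in
  this language. Given $a$, take $B$ and $b$ as in Theorem~\ref{hull}.
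  Enlarge $b$ within $B$, keeping it countable, so that:
  \begin{itemize}
  \item $b$ begins with $a$;
  \item $\tl B_j$ is algebraic over $\pi_j((\tl U \cup b) \cap \tl R_j)$
    for all $j$ (Lemma~\ref{patch}(3));
  \item each archimedean class in the value group of $W_1 \cap \tl B$ is
    represented in $U \cup b$.
  \end{itemize}
  For $y \ne 0$, let $w(y)$ be the least odd $j$ such that $y$ is a unit
  of $W_j$. Let $\lambda$ be the countable tuple of the values of $\ell$
  and $w$ on the coordinates of $b$. Attach two invariants to $a$: the
  quantifier-free type of $b$ over $\tl U$ in the valued field
  $(\tl K,W_1)$, and the type of $\lambda$ over $I(U)$ in
  $(I,<,\text{parity})$.

  Each invariant has at most $2^{\aleph_0}$ values. For the second, this
  is because a short order of size at most $2^{\aleph_0}$ has at most
  $2^{\aleph_0}$ cuts. For the first, consider an algebraically closed
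  valued field of size $2^{\aleph_0}$ with short value group. A $1$-type
  over it is determined by a countable chain of balls. Adjoining an
  element and taking the algebraic closure gives another such field.

  Suppose $a$ and $a'$ have the same invariants. We get a $W_1$-preserving
  isomorphism $\varphi : \tl B \to \tl B'$ over $\tl U$ with
  $\varphi(b) = b'$. We also get an automorphism $\tau$ of
  $(I,<,\text{parity})$ over $I(U)$ with $\tau(\lambda) = \lambda'$. Since
  $w$ is constant on archimedean classes, $\varphi$ carries $W_j$ to
  $W_{\tau(j)}$. By Lemma~\ref{recover},
  $\ell \circ \varphi = \tau \circ \ell$. The description of $B$ in
  Theorem~\ref{hull} now gives $\varphi(B) = B'$. By Theorem~\ref{qe}, $a$
  and $a'$ have the same type over $U$. This proves the bound.

  Now suppose that a formula of $(\Kk,+,\cdot,R_0)$ has the independence
  property. In a Skolemization of the full theory of $\Mm$, take an
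  indiscernible sequence $(c_r)_{r \in \Rr}$ shattered by the formula. Its
  Skolem hull has size $2^{\aleph_0}$. Every interpretable linear order is
  short in the hull. Indeed, an uncountable monotone sequence could be
  taken of the form $t(c_{\bar r_\alpha})$ for a single term $t$. As $\Rr$
  has a countable base, there would be $\alpha<\beta$ and
  $\alpha'<\beta'$ such that $(\bar r_\alpha,\bar r_\beta)$ and
  $(\bar r_{\beta'},\bar r_{\alpha'})$ have the same order type,
  contradicting indiscernibility. So we may take $U$ to be the field of
  this hull. But there are $2^{2^{\aleph_0}}$ types over it, a
  contradiction.
\end{proof}

Hilbertian fields form an elementary class. They are neither algebraically
closed nor real closed, and they have no non-trivial henselian valuations
\cite[Lemma~15.5.4]{FJ}. Combining Proposition~\ref{algebra} with
Theorem~\ref{nip}, we obtain:

\begin{corollary} \label{final}
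  Assume the geometric Lang conjecture. There is a large NIP field that is
  not separably closed, not real closed, and not elementarily equivalent
  to any field with a non-trivial henselian valuation. It can be taken to
  be countable, Hilbertian, and the fraction field of a NIP henselian
  local domain that is not a field.
\end{corollary}

\end{document}
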